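# A Gomory–Hu tree costs polylogarithmically many minimum cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that builds a Gomory–Hu tree of a weighted undirected graph from polylogarithmically many minimum $s$–$t$ cut computations on graphs of the same size. The remaining computation has near-linear work and polylogarithmic depth. So the all-pairs and single-pair minimum cut problems have the same complexity up to polylogarithmic factors, for deterministic, randomized and parallel algorithms alike. One consequence is an algorithm with $\tilde O(m+n^{1.5})$ work and $\tilde O(\sqrt n)$ depth. The proof uses no tree packing, expander decomposition or dynamic data structure.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m$ edges and integer capacities in $[1,W]$. The notation $\tilde O$ hides factors polynomial in $\log(nW)$. We assume $G$ is connected, since components can be treated separately.

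A *Gomory–Hu tree* is a weighted tree on $V$ with the following property. For all $a\ne b$, deleting a lightest edge of the $a$–$b$ path splits $V$ into a minimum $a$–$b$ cut of $G$, whose value is the weight of that edge. The basic question is how much harder this tree is to compute than one minimum cut.

### Previous results

| Authors | Result |
|---|---|
| Gomory and Hu [1] | $n-1$ minimum cuts, deterministic |
| Zhang [2] (the source paper); Abboud et al. [3] | $\tilde O(n^2)$ time, randomized |
| Abboud, Li, Panigrahi, Saranurak [4] | $m^{1+o(1)}$ time, randomized |
| Abboud et al. [5] | $m^{1+o(1)}$ time, deterministic |
| Probst Gutenberg, Kyng, Yuan, Yuan [6] (preprint) | randomized reduction to maximum flows of total size $\tilde O(m)$ for unweighted graphs, and $\tilde O(n^2)$ for weighted graphs |

A deterministic variant of [6], which also calls expander decomposition, was announced in [7]. The algorithms of [4, 5] lose a factor $n^{o(1)}$ outside their flow calls, so even linear-time maximum flow would not make them near-linear.

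To my knowledge, no reduction with polylogarithmic overhead was known for weighted graphs, even with randomization. This account of the literature is from memory. No proof below depends on [2–7].

### New results

**Theorem 1.** A deterministic algorithm computes a Gomory–Hu tree of $G$ with $\tilde O(1)$ calls to a minimum $s$–$t$ cut oracle. Each call is on an undirected graph with $O(n)$ vertices, $O(m)$ edges and integer capacities at most $n^{O(1)}W$. Outside the calls, the algorithm uses $\tilde O(m)$ work and $\tilde O(1)$ parallel depth.

The oracle may return any minimum cut and need not return a flow. A Gomory–Hu tree contains a minimum cut for every pair, so the two problems are equivalent up to polylogarithmic factors.

**Corollary 2.** For polynomially bounded capacities, a Gomory–Hu tree can be computed with high probability

1. in $\tilde O(m+n^{1.5})$ time, and
2. in parallel with $\tilde O(m+n^{1.5})$ work and $\tilde O(\sqrt n)$ depth.

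The first bound is near-linear whenever $m\ge n^{1.5}$. The earlier weighted bounds are near-linear only for $m=\tilde\Omega(n^2)$. With the deterministic flow algorithm of [15], Theorem 1 also recovers the result of [5].

On sparse graphs the concrete bound remains $m^{1+o(1)}$, because that is the best known bound for a single cut. The polylogarithmic factor in Theorem 1 is large, and I have not optimized it.

### Approach

The main task is to find minimum cuts from one source to all terminals. The algorithms of [2–5] use *guide trees*, obtained by packing Steiner trees, and this packing is a bottleneck. We replace guide trees by a ranking of the terminals.

- If the terminals are pairwise $\tau$-connected, we give them polylogarithmically many ranks so that any set of cut value $O(\tau)$ has $O(1)$ terminals of its highest rank. A near-minimum cut has exactly one, called its *leader* (§3).
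- For all leaders of one rank, we compute disjoint regions containing the cuts they lead (§4).
- The cuts sought in one region share a terminal, which severely limits how they can cross. A quicksort-like recursion, with pivots chosen by rank, finds all their values (§5–6).
- A deterministic majority vote selects a source that splits the terminals evenly (§7–8).

Several ideas are borrowed. The reduction to a single source comes from [10], and working one connectivity scale at a time comes from [3]. Thinning terminals deterministically goes back to [8], where it is done with expanders. Inequality (3) below was used for exact Steiner minimum cuts in [12]. Taking the source from a majority connectivity class follows [5].

## 2. Preliminaries

Put $\ell=\lceil\log_2 n\rceil$ and name the vertices $0,\dots,n-1$. Two distinct vertices are congruent modulo at most $\ell$ primes.

Let $\delta(X)$ be the capacity of the cut $(X,V\setminus X)$. Let $\lambda(\cdot,\cdot)$ denote the minimum cut value between two vertices or two disjoint sets. We use the standard inequalities

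$$\delta(X)+\delta(Y)\ge\delta(X\cap Y)+\delta(X\cup Y),\tag{1}$$

$$\delta(X)+\delta(Y)\ge\delta(X\setminus Y)+\delta(Y\setminus X),\tag{2}$$

$$\begin{aligned}\delta(X)+\delta(Y)+\delta(Z)\ge{}&\delta(X\cap Y\cap Z)+\delta(X\setminus(Y\cup Z))\\&+\delta(Y\setminus(X\cup Z))+\delta(Z\setminus(X\cup Y)).\end{aligned}\tag{3}$$

Inequality (3) holds edge by edge, because the membership patterns $111,100,010,001$ are pairwise at Hamming distance two.

### The basic operation

Given $A\subseteq B\subseteq V$ and rewards $r(v)\ge0$, we minimize $\delta(X)-r(X)$ over $A\subseteq X\subseteq B$. By (1), there is a unique inclusion-least minimizer.

This is one minimum cut instance. Contract $A$ to the source and $V\setminus B$ to the sink, using a new vertex if either set is empty. Join each $v\in B\setminus A$ to the source with capacity $r(v)$. To force the least minimizer, clear denominators, multiply all capacities by $n+1$, and join each $v\in B\setminus A$ to the sink with capacity one. Our common denominators will always be $n^{O(1)}$.

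Call $B\setminus A$ the *region* of the instance. The instance has $|B\setminus A|+2$ vertices, and its size is linear in the number of edges touching the region.

When there are no rewards, write $\operatorname{cl}(A,B)$ for the least minimizer. For a fixed source $s$ and $t\neq s$, put
$$M_t=\operatorname{cl}(\{t\},V-s).$$
This is the least minimum cut that contains $t$ and avoids $s$.

**Lemma 3.** Let $\emptyset\neq A\subseteq B\subseteq V-s$ and $Y=\operatorname{cl}(A,B)$.

- (a) If $A\subseteq M_t$, then $Y\subseteq M_t$.
- (b) If $t\in Y$ and $M_t\subseteq B$, then $M_t\subseteq Y$.
- (c) If $t'\in M_t$, then $M_{t'}\subseteq M_t$. Any two sets $M_t,M_{t'}$ are nested or disjoint.

*Proof.* (a) We have $\delta(M_t\cup Y)\ge\delta(M_t)$, so (1) gives $\delta(M_t\cap Y)\le\delta(Y)$. Since $Y$ is the least minimizer, $Y\subseteq M_t$.

(b) We have $\delta(M_t\cup Y)\ge\delta(Y)$, so $\delta(M_t\cap Y)\le\delta(M_t)$. Since $M_t$ is least, $M_t\subseteq Y$.

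(c) The first claim is a case of (b). If $t\notin M_{t'}$ and $t'\notin M_t$, then (2) shows that $M_t\setminus M_{t'}$ is a minimum cut for $t$. It therefore equals $M_t$. ∎

### Cost accounting

Call a deterministic procedure *cheap* if it runs in $\tilde O(1)$ rounds, each consisting of:

- $\tilde O(m)$ work at $\tilde O(1)$ depth, and
- a batch of independent minimum cut instances, with $\tilde O(n)$ vertices and $\tilde O(m)$ edges in total.

Running $\tilde O(1)$ cheap procedures in succession is cheap. All our work outside the oracle consists of arithmetic, relabelling, sorting and prefix sums. In recursions, a call receives its contracted graph and builds its children's graphs from it.

### Two known tools

**Isolating cuts [8, 9].** Let $\Gamma_1,\dots,\Gamma_k$ be disjoint nonempty sets, with $k\ge2$. The sets
$$I_i=\operatorname{cl}\Bigl(\Gamma_i,\;V\setminus\bigcup_{j\ne i}\Gamma_j\Bigr)$$
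are pairwise disjoint and can be computed cheaply.

To recall the method: for each bit position, compute a minimum cut between the groups whose index has a $0$ there and those with a $1$. By (1), $I_i$ lies on the side of $\Gamma_i$ in each of these cuts. This confines the sets $I_i$ to disjoint regions, and one more batch finds them.

**Lovász–Cherkassky theorem [11].** For any vertex set $R$ with $|R|\ge2$ in a capacitated undirected graph, there is a capacity-respecting fractional packing of paths between distinct vertices of $R$ such that, for every $x\in R$, the paths ending at $x$ have total value $\lambda(x,R-x)$.

We use only the existence of this packing.

## 3. Ranking the terminals

Fix a positive integer $\tau$. Say that $D\subseteq R$ *drains in $R$* if
$$\delta(X)\ge\tfrac34\tau\,|X\cap D|\qquad\text{for every }X\subseteq V\text{ with }X\cap R\subseteq D .$$
Subsets of a draining set also drain.

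Let $\rho$ be three times the $(20\ell)$-th prime, and put $L=2\rho\ell$. Both are polylogarithmic in $n$.

**Lemma 4.** Suppose $|R|\ge2$ and at least nine tenths of the vertices $x\in R$ satisfy $\lambda(x,R-x)\ge\tau$. Then we can cheaply find a set of at least $|R|/\rho$ vertices that drains in $R$.

*Proof.* Consider each of the first $20\ell$ primes $p$ and each residue class $H$ of $R$ modulo $p$. Let $X_H$ minimize
$$\delta(X)-\tfrac34\tau|X\cap H|\qquad\text{subject to }X\cap R\subseteq H .$$
Put $D_H=H\setminus X_H$, and return the largest $D_H$.

*Each $D_H$ drains.* If $X\cap R\subseteq D_H$, then $X\cup X_H$ is feasible. Hence
$$\tfrac34\tau|X\cap D_H|\le\delta(X\cup X_H)-\delta(X_H)\le\delta(X).$$

*Some $D_H$ is large.* Attach a new leaf to each $x\in R$ by an edge of capacity $\tau$, and apply the Lovász–Cherkassky theorem to the leaves. This yields a path packing in $G$ in which the paths ending at each $x\in R$ have value at most $\tau$. The value is exactly $\tau$ whenever $\lambda(x,R-x)\ge\tau$.

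Let $h_p(x)\le\tau$ be the value of the paths from $x$ to other residue classes modulo $p$. The two ends of a path are congruent for at most $1/20$ of our primes. So for some $p$,
$$\sum_{x\in R}h_p(x)\ge\tfrac{19}{20}\cdot\tfrac9{10}\,\tau|R|=0.855\,\tau|R|.$$
Fix this $p$. For each of its classes $H$,
$$\sum_{x\in X_H\cap H}h_p(x)\le\delta(X_H)\le\tfrac34\tau|X_H\cap H|.$$
The first inequality holds because all these paths leave $X_H$. The second compares $X_H$ with the empty set.

Put $d=\sum_H|D_H|$. Summing over the classes gives $0.855|R|\le\frac34(|R|-d)+d$, so $d\ge0.42|R|$. One of the $p\le\rho/3$ classes therefore has $|D_H|\ge|R|/\rho$. ∎

From here through §5 we describe one *phase*. Its input is a source $s$, a set $U\ni s$ of *terminals*, and an integer $\tau$ with $\lambda(s,t)\ge\tau$ for all $t\in U-s$. Consequently,

$$\delta(X)\ge\tau\quad\text{whenever }X\text{ contains one terminal and misses another.}\tag{4}$$

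**Lemma 5.** We can cheaply partition $U-s$ into possibly empty sets $D_1,\dots,D_L$ with the following property. Give the terminals of $D_i$ *rank* $i$, and give $s$ rank $L+1$. Then for every $i\le L$,

$$\delta(X)\ge\tfrac34\tau|X\cap D_i|\quad\text{whenever }X\text{ contains no terminal of rank above }i.\tag{5}$$

*Proof.* Start with $R=U$. In step $i$, if $R\ne\{s\}$, obtain $D$ from Lemma 4 and put $D_i=D-s$. If this is empty, let $D_i$ be any one vertex of $R-s$, which drains by (4). Remove $D_i$ from $R$.

Each step removes at least $|R|/(2\rho)$ vertices, so $L$ steps suffice. Property (5) says exactly that $D_i$ drained when it was removed. ∎

Put
$$\eta=\frac{\tau}{30L}.$$
Call $S\subseteq V-s$ *light* if it contains a terminal and $\delta(S)\le\tau+\eta$. Since $\tau+\eta<\frac32\tau$, property (5) shows that a light set has a unique terminal of highest rank. This is its *leader*.

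The goal of the phase is to compute $\lambda(s,t)$ for every terminal $t$ whose set $M_t$ is light.

## 4. Disjoint regions for the leaders

**Lemma 6.** For each $j\le L$ we can cheaply compute pairwise disjoint sets $V_u$, for $u\in D_j$, with $u\in V_u\subseteq V-s$ and the following property. If $t\in U-s$ and $M_t$ is light with leader $u\in D_j$, then $M_t\subseteq V_u$.

*Proof.* Assume $D_j\ne\emptyset$. We let every terminal of a light set learn its leader's name, one bit at a time.

Fix a bit position. For $u\in D_j$, let $b(u)$ be that bit of $u$. We assign bits $b(x)$ to the terminals of ranks $j-1,j-2,\dots,1$, in this order, and maintain the following invariant.

> If $S$ is light with leader $u\in D_j$, then every terminal of $S$ that has a bit has the bit $b(u)$.

Suppose we are at rank $i$, and let $P\subseteq D_i$ be the terminals of this rank that have no bit yet. For $\beta\in\{0,1\}$, call a set *$\beta$-admissible* if each of its terminals of rank above $i$ has rank at most $j$ and bit $\beta$.

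Using the basic operation, find a $\beta$-admissible set $X_\beta$ that minimizes the submodular function
$$F(X)=\delta(X)-\tfrac34\tau|X\cap D_j|-\tfrac13\tau|X\cap P|.$$
Give bit $1$ to $P\setminus X_0$, and bit $0$ to $(P\cap X_0)\setminus X_1$. Repeat with $P'=P\cap X_0\cap X_1$ in place of $P$, until $P$ is empty.

*The invariant is preserved.* Let $S$ be light with leader $u\in D_j$, and let $\beta=b(u)$. Then $S$ is $\beta$-admissible, and so is $S\cup X_\beta$. Hence $F(S\cup X_\beta)\ge F(X_\beta)$, and submodularity gives $F(S\cap X_\beta)\le F(S)$. Applying (5) at rank $j$, we get
$$-\tfrac13\tau|S\cap X_\beta\cap P|\;\le\;F(S\cap X_\beta)\;\le\;F(S)\;\le\;\tfrac14\tau+\eta-\tfrac13\tau|S\cap P|.$$
Since $\frac14\tau+\eta<\frac13\tau$, this forces $S\cap P\subseteq X_\beta$. No vertex of $X_\beta$ receives the bit $1-\beta$ in this step.

*The set $P$ shrinks geometrically.* Comparison with the empty set gives $F(X_0),F(X_1)\le0$. Therefore
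$$F(X_0\cup X_1)+F(X_0\cap X_1)\le0.$$
The union has no terminal of rank above $j$, and the intersection has none of rank above $i$. So (5) gives
$$F(X_0\cup X_1)\ge-\tfrac13\tau|P|,\qquad F(X_0\cap X_1)\ge\bigl(\tfrac34-\tfrac13\bigr)\tau|P'|.$$
Thus $|P'|\le\frac45|P|$, and $O(\ell)$ repetitions finish rank $i$.

*The regions.* Run this process for all $\ell$ bit positions. For $u\in D_j$, let $\Gamma_u$ be the set of terminals of rank at most $j$ whose bits spell $u$. Compute isolating cuts for the groups $\Gamma_u$ together with $\{s\}$, and let $V_u$ be the isolating cut of $\Gamma_u$.

If $M_t$ is light with leader $u$, the invariant gives $M_t\cap U\subseteq\Gamma_u$. So $t\in V_u$, and $M_t$ avoids all the other groups. Lemma 3(b) gives $M_t\subseteq V_u$. ∎

## 5. Searching a region

We first show that all relevant cuts containing a given light set fit inside one set of small cut value.

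**Lemma 7 (envelope).** Let $A\subseteq B\subseteq V-s$, with $A$ light. Using $L+1$ basic operations with regions inside $B\setminus A$, we can compute a set $Z=\operatorname{env}(A,B)$ such that:

- $A\subseteq Z\subseteq B$ and $\delta(Z)\le\frac54\tau$;
- $M_t\subseteq Z$ for every terminal $t$ such that $M_t$ is light and $A\subseteq M_t\subseteq B$.

*Proof.* Put $Z_{L+1}=A$. For $i=L,\dots,1$, let $Z_i$ minimize
$$\delta(X)-2\eta|X\cap D_i|$$
over those sets $Z_{i+1}\subseteq X\subseteq B$ for which $X\setminus Z_{i+1}$ has no terminal of rank above $i$. Return $Z=\operatorname{cl}(Z_1,B)$.

*Containment.* Let $S$ be light with $A\subseteq S\subseteq B$. We show by downward induction that $Z_i$ contains every terminal of $S$ of rank at least $i$. This is vacuous for $i=L+1$.

By the induction hypothesis, $Z_i\cup S$ is feasible in step $i$. The set $Z_i\cap S$ contains $A$ and misses $s$, so (1) and (4) give
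$$\delta(Z_i\cup S)\le\delta(Z_i)+\delta(S)-\tau\le\delta(Z_i)+\eta.$$
If $S\setminus Z_i$ contained a terminal of rank $i$, then $Z_i\cup S$ would have a strictly smaller objective than $Z_i$. This completes the induction.

Taking $S=M_t$ gives $t\in Z_1\subseteq Z$. Lemma 3(b) then gives $M_t\subseteq Z$.

*Cut value.* Suppose $\delta(Z_{i+1})\le\frac54\tau$, and put $k=|(Z_i\setminus Z_{i+1})\cap D_i|$. Optimality gives $\delta(Z_i)\le\delta(Z_{i+1})+2\eta k$. By (5) and (2),
$$\tfrac34\tau k\le\delta(Z_i\setminus Z_{i+1})\le\delta(Z_i)+\delta(Z_{i+1})\le\tfrac52\tau+2\eta k.$$
Since $2\eta\le\tau/15$, this forces $k\le3$. So each step raises the cut value by at most $6\eta$. Inductively, every $Z_i$ has cut value at most $\tau+\eta+6\eta L<\frac54\tau$. Finally, $\delta(Z)\le\delta(Z_1)$. ∎

### The search

Fix $u\in U-s$. The search *offers* cut values to terminals.

Begin by computing $A_0=\operatorname{cl}(\{u\},V_u)$ and offering $\delta(A_0)$ to every terminal in $A_0$. Then call
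$$\mathrm{Search}\bigl(A_0,\;V_u,\;U\cap(V_u\setminus A_0),\;\text{free}\bigr).$$
The last argument is a mode, either *free* or *chain*.

**Search$(A,B,T,\text{mode})$**

1. If $T=\emptyset$ or $\delta(A)>\tau+\eta$, return.
2. Replace $B$ by $\operatorname{env}(A,B)$, and then replace $T$ by $T\cap B$. If $T=\emptyset$, return.
3. Choose a *pivot* $x\in T$ of highest rank. Compute $Y=\operatorname{cl}(A+x,B)$. Offer $\delta(Y)$ to every terminal of $T\cap Y$.
4. Make the following calls in parallel:
   - *inner:* Search$(A,\;Y-x,\;(T\cap Y)-x,\;\text{mode})$;
   - *outer:* Search$(Y,\;B,\;T\setminus Y,\;\text{mode})$;
   - *side*, only if the mode is free: Search$(A,\;B-x,\;T\setminus Y,\;\text{chain})$.

The following facts are immediate by induction. We always have $u\in A\subseteq B\subseteq V_u$. Every offer to $t$ is the cut value of a subset of $V_u$ that contains both $u$ and $t$. In step 3, $\delta(Y)\le\delta(B)\le\frac54\tau$.

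In free mode, $T=U\cap(B\setminus A)$. For a call in chain mode, let $x^*$ and $Y^*$ be the pivot and the set $Y$ of its last free ancestor. Then

$$x^*\notin B,\qquad T=U\cap\bigl(B\setminus(A\cup Y^*)\bigr).\tag{6}$$

**Lemma 8.** If $t$ is a terminal, $M_t$ is light and $u\in M_t\subseteq V_u$, then $t$ is offered $\lambda(s,t)$.

*Proof.* Say that $t$ is *live* in a call if
$$t\in T,\qquad A\subseteq M_t\subseteq B,\qquad \delta(A)\le\delta(M_t).$$
By Lemma 3(a), $A_0\subseteq M_t$. If $t\in A_0$, then $M_t=A_0$ by Lemma 3(b), and we are done. Otherwise $t$ is live in the first call.

Consider a call in which $t$ is live. The call passes step 1, and by Lemma 7, $t$ is still live after step 2. There are four cases.

- **$x\in M_t$ and $t\in Y$.** Lemma 3(a) and (b) give $Y=M_t$. So $t$ is offered $\lambda(s,t)$.
- **$x\in M_t$ and $t\notin Y$.** Lemma 3(a) gives $Y\subseteq M_t$, and $\delta(Y)\le\delta(M_t)$ by the definition of $Y$. So $t$ is live in the outer call.
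- **$x\notin M_t$ and $t\in Y$.** Lemma 3(b) gives $M_t\subseteq Y-x$. So $t$ is live in the inner call.
- **$x\notin M_t$ and $t\notin Y$.** In free mode, $t$ is live in the side call.

The fourth case cannot occur in chain mode. Suppose it did, and consider the sets $Y^*$, $Y$ and $M_t$. All three contain $u$, and none contains $s$. By (6), the terminal $x^*$ lies only in $Y^*$, the terminal $x$ only in $Y$, and the terminal $t$ only in $M_t$. Then (3) and (4) give
$$4\tau\le\delta(Y^*)+\delta(Y)+\delta(M_t)\le\tfrac{15}4\tau,$$
a contradiction.

The set $T$ shrinks in every recursive call, so the first case eventually occurs. ∎

**Lemma 9.** Running the searches for all $u\in U-s$ is cheap.

*Proof.* We first bound the recursion depth. In step 3 we have $T=U\cap X$, where $X$ is either $B\setminus A$ or $B\setminus(A\cup Y^*)$. In both cases $\delta(X)\le\frac{15}4\tau$. By (5), $T$ has at most five terminals of its highest rank.

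Every child's set $T$ is a subset of $T-x$. So a path in the recursion tree has at most five pivots of each rank, and at most $d=5L+1$ calls.

Next we bound the total size. A call with $T\neq\emptyset$ performs at most $L+2$ basic operations, all inside its nonempty region $B\setminus A$. The regions of its children lie inside its own, and the inner and outer regions are disjoint.

Hence a vertex lies in the regions of at most $d$ free calls. Each of those starts at most one chain-mode recursion, in which the vertex lies in at most $d$ regions. So each vertex lies in at most $d+d^2$ regions in one search.

Finally, each vertex belongs to at most one set $V_u$ per rank, and therefore to at most $L$ searches. ∎

## 6. Single-source minimum cuts

**Theorem 10.** Given $K\subseteq V$, $s\in K$ and a number $r$, we can cheaply compute $\lambda(s,t)$ for all $t\in K-s$, together with the maximal members of the family
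$$\{M_t:\ t\in K-s,\ |M_t\cap K|\le r\}.$$

*Proof.* Multiply all capacities by $n$, and add an edge of capacity one from $s$ to each $t\in K-s$. In the resulting graph $G'$, a set $X\subseteq V-s$ has cut value $n\delta(X)+|X\cap K|$.

The minimum cuts for $t$ in $G'$ are therefore those minimum cuts $Y\supseteq M_t$ of $G$ that satisfy $Y\cap K=M_t\cap K$. In particular $M_t$ is unchanged, and
$$\lambda_{G'}(s,t)=n\lambda(s,t)+|M_t\cap K|.$$
Since $|M_t\cap K|<n$, this number determines both terms.

*Values.* Run phases on $G'$, starting with $U=K$ and $\tau=1$. Every offer to $t$ is at least $\lambda_{G'}(s,t)$. By Lemmas 6 and 8, the exact value is offered whenever it is at most $\tau+\eta$.

After a phase, remove from $U$ each terminal whose best offer is at most $\tau+\eta$. That offer is exact. All remaining terminals have connectivity to $s$ greater than $\tau+\eta$, so the next phase can use $\lfloor\tau+\eta\rfloor+1$ in place of $\tau$. After $O(L\log(nW))$ phases, only $s$ remains.

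*Cuts.* Associate each $t$ with a search that made its exact offer. Let $u$ and $V_u$ belong to that search. The offer came from a minimum cut $Y$ of $G'$ with $u,t\in Y\subseteq V_u$. Since $u\in K$, it follows that $u\in M_t\subseteq V_u$.

Group the terminals with $|M_t\cap K|\le r$ by their searches. The sets $M_t$ in one group all contain $u$. By Lemma 3(c) they are nested, and one with the largest $|M_t\cap K|$ contains all the others. Compute that set as $\operatorname{cl}(\{t\},V_u)$.

Each vertex lies in $\tilde O(1)$ of the sets $V_u$ over all phases, so this step is cheap. It lists members of the required family, including all the maximal ones, with total size $\tilde O(n)$.

Now let each vertex of $K$ select the largest listed set containing it, if there is one, breaking ties by position in the list. By Lemma 3(c), the selected sets are exactly the maximal members. ∎

## 7. Choosing the source deterministically

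For an integer $\tau\geq1$, the relation "$a=b$ or $\lambda(a,b)\ge\tau$" is an equivalence relation on $V$. Call its classes *$\tau$-classes*.

If $C$ is a $\tau$-class, then $V\setminus C$ can be partitioned into sets of cut value less than $\tau$. Indeed, fix a source in $C$ and take the maximal sets $M_t$ with $t\notin C$. Call these sets the *branches* of $C$. They are used only in the analysis.

**Lemma 11 (majority vote).** Given $K\subseteq V$ and $\tau$, we can cheaply compute a list of $\tilde O(1)$ vertices of $K$ such that, if a $\tau$-class $C$ contains more than half of $K$, then the list meets $C$.

*Proof.* Put $k=64L$. Let $\mathcal H$ be the family of all residue classes modulo the first $k\ell$ primes. For any vertex $x$ and any set of fewer than $k$ other vertices, some $H\in\mathcal H$ contains $x$ and none of the others. Put $N_0=16|\mathcal H|k\ell$ and $\Phi=\tau|K|$.

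We maintain a set $R\subseteq K$ with nonnegative integer weights $w$ of total at most $\Phi$. Vertices outside $R$ have weight zero. Initially $R=K$ and every weight in $R$ is $\tau$. We return $R$ once its size $N$ is at most $N_0$.

In each round, let
$$Q=\{x\in R: w(x)\le2\Phi/N\},$$
so that $|Q|\ge N/2$. For each $H\in\mathcal H$, *flag* a vertex $x\in H\cap Q$ if either $H\cap Q=\{x\}$ or $\lambda(x,(H\cap Q)-x)<\tau$. Isolating cuts compute the flags cheaply. There are two kinds of round.

**Deletion round: at least $N/k$ vertices are flagged.** Delete the flagged vertices and discard their weight. There are at most $k\ell$ such rounds.

Each $H$ flags at most one vertex of $C$, because two vertices of $C$ in $H\cap Q$ prevent each other from being flagged by $H$. So the total weight that $C$ loses in deletion rounds is at most
$$k\ell\cdot|\mathcal H|\cdot\frac{2\Phi}{N_0}=\frac\Phi8.$$

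**Transfer round: fewer than $N/k$ vertices are flagged.** Every unflagged $x\in Q$ has $\lambda(x,Q-x)\ge\tau$, and $N/k\le|Q|/10$. So Lemma 4 gives a set $D$ that drains in $Q$, with $|D|\ge N/(2\rho)$. We move the weight of $D$ onto $Q\setminus D$ and delete $D$. There are at most $L$ such rounds.

To define the move, put $\kappa=\lceil3|K|/N\rceil\le4|K|/N$. Every weight in $Q$ is at most $\frac34\kappa\tau$. For $P\subseteq Q\setminus D$, let
$$g(P)=\min\{\kappa\delta(X)+w(D\setminus X):\ X\cap P=\emptyset\}.$$
This function is monotone, and $g(\emptyset)=0$. It is submodular: apply (1) to minimizers for $P$ and $P'$, whose intersection avoids $P\cup P'$ and whose union avoids $P\cap P'$. Since $D$ drains in $Q$, we have $g(Q\setminus D)=w(D)$.

List $Q\setminus D$ as $v_1,\dots,v_q$, and put $P_i=\{v_1,\dots,v_i\}$. Add
$$z(v_i)=g(P_i)-g(P_{i-1})\ge0$$
to the weight of $v_i$. These amounts sum to $w(D)$, so total weight is conserved.

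Submodularity gives $z(v_i)\le g(P\cap P_i)-g(P\cap P_{i-1})$ for $v_i\in P$, and hence $z(P)\le g(P)$. For any $S\subseteq V$, take $P=S\cap(Q\setminus D)$ and $X=V\setminus S$ to get
$$z(P)-w(D\cap S)\le\kappa\delta(S).$$
So the weight of $S$ rises by at most $\kappa\delta(S)$. It does not change if $S$ misses $Q$.

At most $N/k$ branches of $C$ contain more than $k$ vertices of $Q$. By the choice of $\mathcal H$, every other branch that meets $Q$ contains a flagged vertex. Thus at most $2N/k$ branches meet $Q$, and in this round $C$ loses weight at most
$$\frac{2N}{k}\,\kappa\tau\le\frac{8\Phi}{k}.$$
Over all transfer rounds, the loss is at most $8L\Phi/k=\Phi/8$.

**The transfer is cheap.** Let $X_i$ be the least minimizer for $g(P_i)$. For $i<j$, the set $X_i\cup X_j$ is feasible for $P_i$, and $X_i\cap X_j$ is feasible for $P_j$. By (1), it follows that $X_j\subseteq X_i$.

Compute $X_0$ and $X_q$, then bisect the range of indices. Once $X_a$ and $X_b$ are known, the middle set is found by one basic operation with region inside $X_a\setminus X_b$. At each of the $O(\ell)$ levels there are at most $n$ instances, and their regions are disjoint.

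**Conclusion.** The class $C$ starts with weight greater than $\Phi/2$ and loses at most $\Phi/4$. So it meets the final set $R$. ∎

**Lemma 12 (balanced split).** Given $K\subseteq V$ with $|K|\ge2$, we can cheaply find $s\in K$ and disjoint sets $S_1,\dots,S_p\subseteq V-s$ such that:

- each $S_i$ is a minimum cut between some $t_i\in K\cap S_i$ and $s$;
- each of the sets $K\cap S_i$ and $K\setminus\bigcup_iS_i$ has at most $\frac34|K|$ vertices.

*Proof.* Let $\tau^*$ be the largest integer for which some $\tau^*$-class $C$ contains more than half of $K$. We have $1\le\tau^*\le mW$.

For any $\tau$, we can test whether $\tau\le\tau^*$. Apply Lemma 11, run Theorem 10 from each listed vertex, and count the vertices of $K$ in its $\tau$-class. Binary search therefore finds $\tau^*$ and a vertex $s\in C\cap K$.

Apply Theorem 10 with this source and $r=\frac34|K|$, and let $S_1,\dots,S_p$ be the sets it returns. It remains to bound the number of uncovered vertices of $K$.

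Call $t\in K-s$ *big* if $|M_t\cap K|>\frac34|K|$. Every uncovered vertex of $K$ other than $s$ is big. If no vertex is big, we are done.

Otherwise the sets $M_t$ of big vertices pairwise intersect, so they form a chain. Let $M$ be the smallest, and put
$$J=\{t\in K-s:M_t=M\}.$$
By Lemma 3(c), every big vertex in $M$ belongs to $J$. So the uncovered vertices lie in $J\cup(K\setminus M)$. Since $|K\setminus M|<|K|/4$, it suffices to prove $|J|\le|K|/2$.

Take distinct $t,t'\in J$ and any cut separating them. Let $X$ be its side that avoids $s$, and say $t\in X$. Then $X$ does not contain $M_t=M$, because it misses $t'$. Hence $\delta(X)>\delta(M)$. So $J$ lies within one $(\delta(M)+1)$-class.

If $|J|>|K|/2$, then $\tau^*>\delta(M)$, and $J$ meets $C$. A vertex $t\in J\cap C$ would then satisfy $\delta(M)=\lambda(s,t)\ge\tau^*$, a contradiction. ∎

## 8. Building the tree

We use the classical theorem of Gomory and Hu [1] in the following form.

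> Maintain a tree whose nodes partition $V$, starting with the single node $V$. For a node $K$, form $G_K$ by contracting, for each component of the tree minus $K$, all vertices in that component. A *step* takes distinct $s,t\in K$ and any minimum $s$–$t$ cut of $G_K$. It splits $K$ along this cut and joins the two parts by an edge whose weight is the cut value. Each former neighbour of $K$ is attached to the part on whose side its contracted vertex lies. When all nodes are singletons, the tree is a Gomory–Hu tree.

**Proof of Theorem 1.** We work in stages. In each stage, apply Lemma 12 to $(G_K,K)$ for all nonsingleton nodes $K$ in parallel, and split off all the sets $S_i$.

This is a valid sequence of Gomory–Hu steps. After $S_1,\dots,S_{i-1}$ have been contracted, the disjoint set $S_i$ is still a minimum $t_i$–$s$ cut. Node sizes shrink by a factor of at least $4/3$ per stage, so there are $O(\log n)$ stages.

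We now bound the total size of the graphs $G_K$ in one stage, with parallel edges merged. Each tree edge contributes two contracted vertices, so there are fewer than $3n$ vertices in total.

To count edges, root the tree. In each $G_K$, consider the edges touching the contracted vertex on the parent's side. There are fewer than $3n$ of these over all $K$. Every other edge of $G_K$ comes from an edge of $G$ whose endpoints lie in nodes with lowest common ancestor $K$. So there are at most $m+3n$ edges in total.

An edge of $G_K$ contributes to at most three of its children's graphs, so the graphs of the next stage can be built by sorting. Every $G_K$ is connected and has total capacity at most $mW$. Hence the whole algorithm is cheap. All thresholds, rewards and scaled capacities are at most $n^{O(1)}W$.

Finally, each individual instance has $O(n)$ vertices and $O(m)$ edges. So each batch can be divided into $\tilde O(1)$ groups, each with $O(n)$ vertices and $O(m)$ edges in total. Within a group, identify all sources and identify all sinks. A minimum cut of the resulting graph restricts to a minimum cut of every instance in the group. This gives $\tilde O(1)$ oracle calls altogether. ∎

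**Proof of Corollary 2.** For polynomially bounded integer capacities, maximum flow can be computed with high probability in $\tilde O(m+n^{1.5})$ time [13]. It can also be computed with $\tilde O(m+n^{1.5})$ work and $\tilde O(\sqrt n)$ depth, and the same parallel bounds hold for directed reachability [14]. Reachability in the residual graph turns a maximum flow into a minimum cut. Apply Theorem 1 and take a union bound over its calls. ∎

## References

1. R. Gomory, T. C. Hu. Multi-terminal network flows. *J. SIAM*, 1961.
2. T. Zhang. Gomory-Hu trees in quadratic time. arXiv, 2021.
3. A. Abboud, R. Krauthgamer, J. Li, D. Panigrahi, T. Saranurak, O. Trabelsi. Breaking the cubic barrier for all-pairs max-flow: Gomory-Hu tree in nearly quadratic time. FOCS 2022.
4. A. Abboud, J. Li, D. Panigrahi, T. Saranurak. All-pairs max-flow is no harder than single-pair max-flow: Gomory-Hu trees in almost-linear time. FOCS 2023.
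5. A. Abboud, R. Kyng, J. Li, D. Panigrahi, M. Probst Gutenberg, T. Saranurak, W. Yuan, W. Yuan. Deterministic almost-linear-time Gomory-Hu trees. FOCS 2025.
6. M. Probst Gutenberg, R. Kyng, W. Yuan, W. Yuan. A simple and fast reduction from Gomory-Hu trees to polylog maxflows. arXiv, 2025.
7. M. Probst Gutenberg, W. Yuan. A simple deterministic reduction from Gomory-Hu tree to maxflow and expander decomposition. arXiv, 2025.
8. J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
9. A. Abboud, R. Krauthgamer, O. Trabelsi. Subcubic algorithms for Gomory-Hu tree in unweighted graphs. STOC 2021.
10. A. Abboud, R. Krauthgamer, O. Trabelsi. Cut-equivalent trees are optimal for min-cut queries. FOCS 2020.
11. L. Lovász. On some connectivity properties of Eulerian graphs, 1976. B. Cherkassky. A solution of a problem on multicommodity flows in a network, 1977.
12. Y. Dinitz, A. Vainshtein. The connectivity carcass of a vertex subset in a graph and its incremental maintenance. STOC 1994. Z. He, S.-E. Huang, T. Saranurak. Cactus representations in polylogarithmic max-flow via maximal isolating mincuts. SODA 2024.
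13. J. van den Brand, Y. T. Lee, Y. P. Liu, T. Saranurak, A. Sidford, Z. Song, D. Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC 2021.
14. J. van den Brand, H. Gholizadeh, Y. Jiang, T. de Vos. Parallel minimum cost flow in near-linear work and square root depth for dense instances. SPAA 2025.
15. J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
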